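\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\step}[1]{\smallskip\noindent{\bf Step #1: }}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}\newcommand{\cE}{\mathcal E}
\newcommand{\bG}{\mathbf G}\newcommand{\Ab}{\mathsf A}
\newcommand{\g}{\mathfrak g}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}

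\begin{document}

\begin{center}
{\LARGE\bf Finite generation of automorphism groups\\[2mm] of Calabi-Yau manifolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $X$ be a Calabi-Yau manifold of any dimension which is not birational to a finite quotient of an abelian variety. We prove that $\Aut(X)$ is finitely generated, as the Morrison-Kawamata cone conjecture predicts. Two results take the place of the Torelli theorem and of the Beauville-Bogomolov form. The first says that an automorphism of positive entropy either has the numerical behaviour familiar from hyperk\"ahler manifolds, or produces a fibration invariant under a finite index subgroup of $\Aut(X)$. The second holds on every projective manifold: any divisor class is a difference of two effective real divisors whose degrees are bounded by its Hodge norm, up to a constant depending only on the dimension.
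\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Automorphisms and the nef cone}

In this paper a {\bf Calabi-Yau manifold} is a simply connected complex projective manifold $X$ of dimension $n\geq 3$ with $K_X\sim 0$ and $H^0(\Omega^p_X)=0$ for $0<p<n$. The group $\Aut(X)$ acts with finite kernel on the real N\'eron-Severi space $N^1(X)$, preserving the integral lattice and the nef cone. Let $\bG$ be the identity component of the Zariski closure of its image. We write $\Gamma\subset\Aut(X)$ for the preimage of $\bG(\R)^\circ$, a subgroup of finite index.

A {\bf fibration} is a surjective morphism $f:X\to Y$ with connected fibres, where $Y$ is normal and projective and $0<\dim Y<n$. It is {\bf invariant} if $\Gamma$ permutes its fibres. An automorphism has {\bf positive entropy} if its spectral radius on $N^1(X)$ exceeds $1$.

\subsection{Morrison-Kawamata cone conjecture and finite generation}

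The cone conjecture \cite{Mor,Kaw} asks for a rational polyhedral fundamental domain for $\Aut(X)$ on the effective nef cone. It implies that $\Aut(X)$ is finitely generated \cite{Loo}. This is a real restriction, since a discrete automorphism group of a projective manifold can be infinitely generated \cite{Les,DO}.

For hyperk\"ahler manifolds the conjecture is a theorem of Amerik and Verbitsky \cite{AV}; see \cite{CF} for finite generation. Their proof takes place in the hyperbolic space of the Beauville-Bogomolov form, and the automorphisms come from the Torelli theorem. Neither tool is available for Calabi-Yau manifolds. To our knowledge, finite generation has been established only for special families and for small Picard number, as in \cite{LP,LOP}. Recently Xu \cite{Xu} proved the cone conjecture for rationally connected Calabi-Yau pairs, and Serebrennikov \cite{Ser} showed that polarizations of bounded degree form finitely many orbits. We use both results.

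\subsection{Main results}

\begin{theorem}\label{main}
Let $X$ be a Calabi-Yau manifold which is not birational to a finite quotient of an abelian variety. Then $\Aut(X)$ is finitely generated.
\end{theorem}

\pf See Section \ref{final}. \qed

\medskip

Invariant fibrations are handled by passing to their bases. In their absence, the next theorem brings back hyperbolic geometry.

\begin{theorem}\label{intro-split}
Let $X$ be as above, and let $g\in\Aut(X)$ have spectral radius $\lambda>1$. If $X$ has no invariant fibration, then there are nef classes $D^\pm$ such that $g^*D^\pm=\lambda^{\pm1}D^\pm$ and $D^++D^-$ is big. Every eigenvalue of $g$ on $N^1(X)$ then has modulus $\lambda$, $1$ or $\lambda^{-1}$.
\end{theorem}

\pf See Theorem \ref{split} and Lemma \ref{spectrum}. \qed

\medskip

It follows that $\bG$ has real rank one. We then have to produce automorphisms, which we do by finding big line bundles of bounded degree. The tool is the following general inequality.

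\begin{theorem}\label{intro-diff}
Let $X$ be a projective manifold of dimension $n\geq3$, and $H$ an ample class proportional to a rational one, with $H^n=1$. Every $x\in N^1(X)$ can be written as $E_1-E_2$, where the $E_i$ are effective $\R$-divisors and
\[ E_i\cdot H^{n-1}\leq C_n\big(2(x\cdot H^{n-1})^2-x^2\cdot H^{n-2}\big)^{1/2}. \]
\end{theorem}

\pf See Subsection \ref{diff}. \qed

\begin{remark}
We do not prove the cone conjecture itself, and we leave open the case of manifolds birational to torus quotients. Several results quoted in Subsection \ref{quoted} are recent preprints. Among them is the existence of good minimal models \cite{OAI}. It enters only through Theorem \ref{base}, in dimension less than $n$, so for $n\leq4$ the classical case suffices.
\end{remark}

Section \ref{prelim} collects known results. Section \ref{compactness} proves Theorem \ref{intro-diff}. In Section \ref{jets} we bound the second Chern class from both sides, and Section \ref{entropy} applies these bounds to automorphisms.

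\section{Preliminaries}\label{prelim}

A {\bf polarization} on an $n$-dimensional variety is an ample class $H$, proportional to a rational one, with $H^n=1$. We put $\deg x=x\cdot H^{n-1}$. When we speak of sections of $kM$, the number $k$ is large and $kM$ is Cartier; auxiliary constants are chosen to make this possible. We write $x\leq y$ if $y-x$ is pseudoeffective, and $x=P_\sigma(x)+N_\sigma(x)$ for the divisorial Zariski decomposition \cite{Nak}. The numerical dimension of a nef class $D$ is denoted by $\nu(D)$.

A virtually solvable subgroup of $GL(\rho,\Z)$ is finitely generated. In particular, a subgroup of $\Aut(X)$ without elements of positive entropy is finitely generated, since its image is virtually unipotent.

\subsection{Varieties with trivial canonical class}\label{quoted}

Tensor operations on singular varieties are taken in the reflexive sense. A {\bf tensor sheaf} is a sum of direct summands of sheaves $T^{\otimes a}\otimes\Omega^{\otimes b}$.

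\begin{theorem}\label{structure}
Let $Y$ be projective, with canonical singularities and $K_Y\sim0$.
\begin{description}
\item[(i)] Some Galois quasi-\'etale cover of $Y$ is a product of an abelian variety, irreducible Calabi-Yau varieties and irreducible symplectic varieties \cite{HP,GGK}.
\item[(ii)] If $\cF$ is a subsheaf of a tensor sheaf, then $-c_1(\cF)$ is pseudoeffective \cite{CP}.
\item[(iii)] Let $Y$ be irreducible Calabi-Yau of dimension $n$. Then $T_Y$ is stable. A numerically trivial rank one subsheaf of a tensor sheaf on $Y$, or on $Y\times Y$, is parallel. Its general fibre is therefore invariant under $SL_n$, or under $SL_n\times SL_n$ \cite{GGK}. The orbifold Chern number $Q(H)=c_2(Y)\cdot H^{n-2}$ is positive for every ample $H$ \cite{LT}.
\item[(iv)] Nef and big real classes are semiample. If $Y$ is $\Q$-factorial, the nef cones of its small $\Q$-factorial modifications are locally finite in the big cone \cite{BCHM}.
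\end{description}
\end{theorem}

\begin{theorem}\label{bounded}
Let $Y$ be as in Theorem \ref{structure}, $\Q$-factorial, and let $L$ range over big integral divisors on $Y$. Then $\vol(L)\geq c(\dim Y)>0$. If $Y$ is a Calabi-Yau manifold, then for every $v$ the classes $P_\sigma(L)$ with $\vol(L)\leq v$ form finitely many $\Bir(Y)$-orbits.
\end{theorem}

\pf By \cite[Corollaries 1.4, 1.6]{Bir}, a bounded multiple of $L$ defines a birational map, and the polarized ample models with $\vol(L)\leq v$ are bounded. By the klt versions of the main theorems of \cite{Ser}, crepant birational Calabi-Yau varieties with bounded polarizations form finitely many polarized isomorphism classes. \qed

\begin{theorem}[\cite{HH}]\label{termination}
If the boundary of a projective klt pair contains an effective ample $\R$-divisor, then every minimal model program for this pair terminates.
\end{theorem}

\begin{theorem}\label{base}
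Let $f:X\to Y$ be a fibration of a Calabi-Yau manifold.
\begin{description}
\item[(i)] The image $\Aut(Y)^*$ of $\Aut(Y)$ in $GL(N^1(Y))$ is finitely generated.
\item[(ii)] A polyhedral cone of $f$-effective classes meets the relative ample cones of only finitely many marked minimal models of $X$ over $Y$.
\end{description}
\end{theorem}

\pf Good minimal models exist by \cite{OAI}. Given this, (ii) is proved in \cite{LZ}; see also \cite[Section 4]{HPX}. The base $Y$ is rationally connected \cite{KL} and underlies a klt Calabi-Yau pair \cite{Amb}. By \cite[Theorem 1.3]{Xu}, the cone conjecture holds for a small $\Q$-factorialization of this pair. The nef cone of $Y$ is a face of its nef cone. By \cite[Section 4]{Loo}, the stabilizer of this face acts on it through a finitely generated group, which has finite index in the group of all lattice automorphisms of the face. \qed

\subsection{A Morse inequality}

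Let $H$ be a polarization on a klt variety $Y$ of dimension $n\geq3$. Fix a large $e$, and a flag $Y=Y_n\supset\dots\supset Y_2=S\supset Y_1$ cut out by very general members of $|eH|$. Suppose that $V$ is reflexive and that $V|_{Y_1}$ is semistable of degree zero. Restricting along the flag, we find for every subsheaf $\cF\subset V$
\begin{equation}\label{h0}
h^0(Y_j,\cF(aH))\leq \rk\cF\cdot e^{n-j}(a+O(1))_+^j/j!\,,
\end{equation}
with $O(1)$ independent of $V$ and $\cF$.

We consider two sequences of such sheaves. The first is $V_k=\cO(ky)$, where $Y$ is smooth and $\deg y=0$; here we put $\kappa=-y^2\cdot H^{n-2}$. The second is $V_k=\Sym^k\Omega_Y$, where $K_Y\sim0$; here we put $\kappa=2Q(H)/(n^2+n)$.

\begin{lemma}\label{morse}
Assume that $H^1(S,V_k(sH))=0$ whenever $s\leq-ak$ and $k$ is large. Then, locally uniformly in $b>0$,
\[ h^0(Y,V_k(bkH))\geq \frac{k^n\rk V_k}{n!}\Big(b^n-\binom n2\kappa\,(a+b)^{n-2}-o(1)\Big). \]
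\end{lemma}

\pf Put $\varphi_j(s)=(h^0-h^1)(Y_j,V_k(sH))$. For $j\geq2$ it vanishes when $s\ll0$, by the Enriques-Severi-Zariski lemma. The restriction sequence gives $\varphi_j(s)-\varphi_j(s-e)\geq\varphi_{j-1}(s)$. On $S$ we have $\varphi_2=\chi-h^2$. So Riemann-Roch and \eqref{h0}, applied to $V_k^*$, give
\[ \varphi_2(s)\geq \tfrac12 e^{n-2}\rk V_k\cdot\big(s_+^2-\kappa k^2-o(k^2)\big)\qquad (-ak\leq s\leq bk). \]
For $s\leq -ak$ we have $\varphi_2(s)=0$. Now sum $n-2$ times. \qed

\section{The Hodge norm and a compactness criterion}\label{compactness}

\subsection{Differences of effective divisors}\label{diff}

Let $X$ and $H$ be as in Theorem \ref{intro-diff}. Put $q(x,y)=xyH^{n-2}$ and $|x|^2=2(\deg x)^2-q(x,x)$. By the Hodge index theorem this is a Euclidean norm, and $|q(x,y)|\leq|x||y|$. In this subsection, implied constants depend only on $n$.

We call an effective $\R$-divisor $M$ {\bf $q$-nef} if $q(M,G)\geq0$ for each of its components $G$.

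\begin{lemma}\label{reflect}
Let $M\equiv aH-y$ be $q$-nef, with $\deg y=0$. Then $y+bH$ is pseudoeffective for some $b\lesssim|y|^{2/n}a^{1-2/n}\leq a$.
\end{lemma}

\pf The components of $M$ meet a general $S$ in irreducible curves, so $M|_S$ is nef. In particular $|y|\leq a$. After a small perturbation, $y$ is rational and $(aH-y)|_S$ is ample. By Kodaira vanishing, Lemma \ref{morse} applies, and it gives the bound. \qed

\begin{lemma}\label{zariski}
Let $E$ be an effective $\R$-divisor, and $z$ a class such that $q(E-z,G)\geq0$ for all components $G$ of $E$. Let $a\geq2\deg E$. Then $aH+E\equiv M+F$, where $M$ is $q$-nef, $F$ is effective and $|F|\leq|z|$.
\end{lemma}

\pf Represent $aH$ by a multiple of a general very ample divisor. Distinct prime divisors have non-negative $q$-product. Hence, as in the construction of the Zariski decomposition on a surface, $aH+E$ has a largest $q$-nef subdivisor $M$. The remainder $F$ is a subdivisor of $E$, and $q(M,F)=0$. Therefore $q(F,F)=a\deg F+q(E,F)\geq a\deg F+q(z,F)$, and
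\[ |F|^2\leq 2(\deg F)^2-a\deg F-q(z,F)\leq|z||F|. \eqno\qed \]

\noindent{\bf Proof of Theorem \ref{intro-diff}:}
Let $t$ be the best constant for the given pair $(X,H)$. It is finite, and we may assume $t\geq1$. Let $|x|=1$. Write $x\equiv E_1-E_2$, where the $E_i$ have degree at most $2t$ and no common component.

Apply Lemma \ref{zariski} with $E=E_1$ and $z=x$. We get $4tH+E_1\equiv M+F$ with $|F|\leq1$. By Lemma \ref{reflect}, $M\leq bH$ for some $b\lesssim t$. So $F-x+bH$ is big, and it is represented by an effective $\R$-divisor $E$ of degree $\lesssim t$.

Apply Lemma \ref{zariski} to this $E$, with $z=F-x$. We get an effective $F'$ with $|F'|\leq2$, such that $aH-(x-F+F')$ is $q$-nef for some $a\lesssim t$. Since $|x-F+F'|\leq4$, Lemma \ref{reflect} shows that $x+F'+b'H$ is big for some $b'\lesssim t^{1-2/n}$. Now
\[ x=(x+F'+b'H)-(F'+b'H). \]
As $x$ was arbitrary, $t\lesssim t^{1-2/n}$. So $t$ is bounded. \qed

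\subsection{Nef classes with a bounded lattice basis}

For a nef class $N$ with $N^n=1$, put $|x|_N^2=2(xN^{n-1})^2-x^2N^{n-2}$.

\begin{corollary}\label{compact}
Let $X$ be a Calabi-Yau manifold and $r>0$. Consider the nef classes $N$ with $N^n=1$ for which the N\'eron-Severi lattice has a basis $e_1,\dots,e_\rho$ with $|e_i|_N\leq r$. These classes lie in the $\Aut(X)$-orbit of a bounded set.
\end{corollary}

\pf Choose a polarization $H$ so close to $N$ that $N/2\leq H\leq2N$ and $|e_i|_H\leq2r$. By Theorem \ref{intro-diff}, there is a class $E$ of bounded degree with $\pm e_i\leq E$ for all $i$. Take a lattice point $L$ in $H+\rho E+\sum[0,1]e_i$. It is big and has bounded degree, hence bounded volume.

By Theorem \ref{bounded}, $P=P_\sigma(L)$ lies in one of finitely many $\Bir(X)$-orbits, and its volume is bounded below. Regard $P$ as a nef class on a blow-up. All numbers $H^iP^{n-i}$ are bounded, by the Khovanskii-Teissier inequalities. Siu's inequality then gives $cP\leq H\leq c^{-1}P$ for a uniform $c>0$.

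Thus a $\Bir(X)$-translate of $N$ lies in a fixed compact subset of the big cone. This subset meets only finitely many translates of the nef cone, and the stabilizer of the nef cone is $\Aut(X)$. \qed

\section{Jets and the second Chern class}\label{jets}

\subsection{Widths of a linear series}

The following is a variant of the differentiation method of \cite{EKL,Naka} and of the successive minima of \cite{AI}.

Let $M$ be a big class, proportional to a rational one, on a projective manifold $Z$ of dimension $d$. Put $R_k=H^0(kM)$. Filter $R_k\otimes\cO_Z$ by the order of vanishing at the variable point of $Z$. The graded pieces are the sheaves of initial forms
\[ I_{k,j}\subset\Sym^j\Omega_Z\otimes\cO(kM). \]
At the geometric generic point, we regard initial forms as polynomials on the tangent space. They are closed under products. They are also closed under directional derivatives $\partial_v$, as one sees by differentiating a family of sections with respect to the point.

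\begin{definition}
The {\bf width} of a non-zero tangent vector $v$ at the geometric generic point is
\[ w(v)=\sup\{i/k\ :\ \partial_v^iI_{k,j}\neq0\text{ for some }j\}. \]
We put $\tau(M)=\max w$ and $\varepsilon(M)=\inf w$.
\end{definition}

Width is subadditive in $v$, and does not decrease when a big class is added to $M$. The number $\tau(M)$ is the largest asymptotic order of vanishing of sections at a very general point. Counting monomials, we get $\vol(M)\leq d!\prod w(v_i)$ for every basis $v_i$. For $a<w(v)$, some initial form of degree $ak$ does not vanish at $v$. Hence, by Nadel vanishing, $kM$ generates jets of order $\varepsilon(M)k/2$ at a general point. In particular,
\begin{equation}\label{between}
\varepsilon(M)/2\leq\vol(M)^{1/d}\leq d\,\tau(M).
\end{equation}

\begin{lemma}\label{gap}
For every $K\geq K_0(d)$ there is a $K'=K'(d,K)$ with the following property. If $\tau>K'\varepsilon$, then for some $s\in[\tau/K',\tau/K)$ no width lies in $(s,Ks]$, and the vectors of width at most $s$ define a saturated subsheaf $0\neq\cF\subsetneq T_Z$. Moreover:
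\begin{description}
\item[(i)] $\cF$ is a foliation with algebraic leaves. A section of $kM$ vanishing to order $\tau k/2$ at a very general point vanishes to order $\tau k/4$ along its leaf.
\item[(ii)] If $\gamma$ is a movable curve class for which $\Omega_Z$ is semistable of degree zero, then $-c_1(\cF)\cdot\gamma\leq (M\cdot\gamma)/s$.
\end{description}
\end{lemma}

\pf The span of $\{w\leq s\}$ jumps at $d$ values $s_1\geq\dots\geq s_d$, counted with multiplicity. By subadditivity, all widths lie in $\bigcup[s_i,ds_i]$. This gives $s$ and $\cF$. Let $p=\rk\cF$.

(i) Let $B_a(x)$ be the asymptotic base locus of the sections of $kM$ having order greater than $ak$ at $x$. Ambro and Ito \cite{AI} define $\varepsilon_i$ as the infimum of those $a$ for which $B_a(x)$ has codimension less than $i$ at a very general $x$. They prove that $\prod\varepsilon_i\leq\vol(M)$.

The tangent cone of $B_a(x)$ consists of vectors of width at most $a$, so $\varepsilon_i\geq s_i$. Since $\vol(M)\leq d!\prod s_i$, we get $\varepsilon_i\leq d!\,s_i$. Put $a_0=2d!\,s$. Then $B_{a_0}(x)$ has a $p$-dimensional component $Z_x$ through $x$, with tangent cone $\cF_x$. It remains a component of $B_a(x)$ for $a_0\leq a<Ks$.

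By differentiation \cite{EKL,Naka}, a section of order $ak$ at $x$ has order at least $(a-a_0)k$ along $Z_x$. So $Z_y\subset B_{3a_0}(x)$ for very general $y\in Z_x$, which forces $Z_y=Z_x$. This proves (i).

(ii) Put $\delta=-c_1(\cF)\cdot\gamma\geq0$. The annihilator $\cF^\perp\subset\Omega_Z$ has degree $-\delta$. Write its last Harder-Narasimhan quotient as $\cF^\perp/\cF_1^\perp$, where $\cF\subsetneq\cF_1$. The maximal slopes of $\Omega_Z/\cF^\perp$, $\cF^\perp/\cF_1^\perp$ and $\cF_1^\perp$ are at most $\delta$, $-\delta/d$ and $0$.

Refine the filtration of $R_k\otimes\cO_Z$ by the degree $b$ of the initial form along $\cF_1$, and then by its degree $a$ along $\cF$. Each graded piece has slope at most $kM\cdot\gamma+a\delta-(b-a)\delta/d$. We always have $a\leq dsk$.

Some vector of $\cF_1$ has width greater than $Ks$. So some element of $R_{k/2}\otimes\cO_Z$ has $b\geq Ksk/2$. Its products with $R_{k/2}$ show that the average of $b$ on $R_k$ is at least $2^{-d-2}Ksk$. The average slope is zero, whence
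\[ M\cdot\gamma\geq \big(2^{-d-2}K/d-d-1\big)s\delta\geq s\delta. \eqno\qed \]

\subsection{Two-sided bounds for \texorpdfstring{$c_2$}{c2}}

\begin{theorem}\label{c2}
Let $Y$ be a $\Q$-factorial irreducible Calabi-Yau variety of dimension $n\geq3$, and $g$ a birational self-map which is an isomorphism in codimension one. Consider a sequence of polarizations $H$ such that:
\begin{description}
\item[(a)] for a fixed $C_0$, the classes $C_0H-(g^{\pm1})^*H$ lie in the interior of the movable cone;
\item[(b)] the least degree of a non-zero $g$-invariant pseudoeffective integral class tends to infinity.
\end{description}
Then $Q(H)$ is bounded above, and bounded away from zero.
\end{theorem}

\pf Implied constants may depend on $Y$ and $C_0$, but not on $H$. We freely discard finitely many terms of the sequence.

\step1 {\it $\tau(H)\asymp\varepsilon(H)\asymp1$.}
Otherwise Lemma \ref{gap} applies, with $K>C_0$. By (a), $g$ changes widths by a factor of at most $C_0$, so $\cF$ is $g$-invariant. The class $-c_1(\cF)$ is pseudoeffective and invariant, and has bounded degree. It vanishes by (b), which contradicts the stability of $T_Y$.

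\step2 {\it Every prime divisor $G$ has $\deg G\gtrsim1$.}
On a resolution of $g$, consider the two nef pull-backs of $H$. By (a) and the negativity lemma, $C_0$ times either one, minus the other, restricts to an effective class on the transform of $G$. So $\deg g^*G\asymp\deg G$.

Assume $\deg G\leq1$. Put $G_i=(g^i)^*G$ and $E=G_0+\dots+G_{\rho+n}$, where $\rho$ is the Picard number. By (b), the divisors $G_0,\dots,G_\rho$ are distinct. So they support the divisor of a non-constant function $u$. Let $r$ be maximal such that $u,g^*u,\dots,(g^{r-1})^*u$ are algebraically independent. Their logarithmic differentials span a $g$-invariant saturated subsheaf $\cF\subset\Omega_Y$, with $-c_1(\cF)\leq E$.

As in Step 1, this forces $\cF=\Omega_Y$. So $E$ is big, and $\deg E\geq\vol(E)^{1/n}\gtrsim1$ by Theorem \ref{bounded}.

\step3 {\it Let $\mu\geq0$ be the least number such that $\Omega_Y\langle\mu H\rangle$ is nef on the orbifold surface $S$. Then $\mu\lesssim1$.}

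Fix a small $\eta>0$. By Step 1, $kH$ generates jets of order $m\asymp k$ at a general point. So the sheaf of $m$-jets of $kH$ contains a trivial subsheaf of the same rank $N$. Twisting by $lkH$, we get
\[ \sum_{j\leq m}h^0\big(\Sym^j\Omega_Y((l+1)kH)\big)\geq N\,h^0(lkH). \]
Take for $l$ a large constant, and compare with \eqref{h0}. We find arbitrarily large $j$, and $a\lesssim j$, such that the sections of $V=\Sym^j\Omega_Y(aH)$ generate a subsheaf of rank at least $(1-\eta)\rk V$.

Let $\pi:P\to Y$ be the bundle of tangent lines over the orbifold locus. Let $\xi$ be the tautological class, so that $\pi_*\cO(j\xi)=\Sym^j\Omega_Y$. Suppose that $\mu$ is large. There is a smooth curve $C$ mapping to $P|_S$ with
\[ -\mu H\cdot C\leq\xi\cdot C<-\tfrac\mu2H\cdot C. \]
The bundle $\Omega_Y|_C$ has degree zero and slopes at least $-\mu H\cdot C$. Also $\Omega_{P/Y}\subset\pi^*\Omega_Y(-\xi)$. So the slopes of $\Omega_P|_C$ are at most $(n+1)\mu H\cdot C$.

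Take $a'=\mu j/4+O(1)$. A section of $j\xi+a'H$ of order exactly $i$ along the image of $C$ gives a non-zero section of $\Sym^i\Omega_P(j\xi+a'H)|_C$. Hence $i\geq cj$, where $c=c(n)>0$. Consider the locus where all sections of $j\xi+a'H$ have order at least $cj$. It contains the image of $C$, and $S$ is very general. So it has a component $\Sigma$ which dominates either $Y$ or a prime divisor $G$.

By (a), the class $a'H-a(g^i)^*H$ has sections without fixed components for $0\leq i\leq J$, where $J\to\infty$ with $\mu$. Multiplying by these sections, we see that all sections of $j\xi+aH$ have order at least $cj$ along each $g^i\Sigma$.

If $\Sigma$ dominates $Y$, the sections of $V$ lie in a subsheaf of rank at most $(1-c')\rk V$, with $c'=c'(n)>0$. This is excluded when $\eta<c'/2$. So $\Sigma$ dominates $G$. Near a general point of $g^iG$, the sheaf $V$ then has a quotient bundle of rank at least $c'\rk V$ in which all sections vanish to order $cj/2$ along $g^iG$. This quotient records the fibrewise jets of order $cj/2$ along a local section of $P$ which lies in $g^i\Sigma$ over $g^iG$.

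Choose a maximal generically independent set of sections of $V$. The trivial sheaf they span has colength $\gtrsim j\rk V$ in its saturation, along each $g^iG$. The saturation has degree at most $a\rk V$. So the distinct divisors among the $g^iG$ have bounded total degree. By Step 2, their number is bounded. For large $J$, the divisor $G$ is therefore periodic, and the sum of its orbit contradicts (b).

This proves Step 3. Since $c_2\leq c_1^2$ for a nef bundle on $S$, we obtain $Q(H)\lesssim1$.

\step4 {\it Volumes.}
Suppose from now on that $Q(H)\to0$. Fix a large $R$; implied constants will not depend on it. By Step 3, $T_Y\langle CH\rangle$ is ample on $S$ for some $C\lesssim1$. So Lemma \ref{morse} applies with $a\lesssim1$, by Griffiths vanishing on the orbifold $S$. Far enough in the sequence, it shows that $H+2R\xi$ is big, and that
\begin{equation}\label{full}
h^0(\Sym^j\Omega_Y(kH))\asymp j^{n-1}k^n\qquad(Rk/4\leq j\leq Rk).
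\end{equation}

Let $\pi:P_i\to Y^i$, $i=1,2$, be the bundles of tangent lines of $Y$ and of $Y\times Y$. We compactify them smoothly, so that sections of $j\xi$ correspond to reflexive symmetric differentials \cite[V.3.23]{Nak}. On $Y^2$, let $H$ denote the sum of the two pull-backs. Put $M_i=H+R\xi$ on $P_i$. By \eqref{h0} and \eqref{full}, the numbers $\sigma_i=\vol(M_i)^{1/\dim P_i}$ satisfy
\[ \sigma_1\asymp R^{\frac{n-1}{2n-1}},\qquad \sigma_2\asymp R^{\frac{2n-1}{4n-1}},\qquad 1\ll\sigma_1\ll\sigma_2\ll R^{1/2}. \]

The group $\C^*$ acts on $P_2$ by scaling the first summand of the tangent space. An eigenvector in $H^0(kM_2)$ is a section of $(j\xi+kH)\boxtimes(j'\xi+kH)$ on $P_1\times P_1$, with $j+j'=Rk$. Both factors are dominated by $2kM_1$. Hence, for very general $x,x'\in P_1$, possibly equal,
\begin{equation}\label{eigen}
\text{an eigenvector has order at most $4k\tau(M_1)$ at $(x,x')$.}
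\end{equation}

\step5 {\it $\tau(M_i)\asymp\varepsilon(M_i)\asymp\sigma_i$ for $i=1,2$.}
We treat $i=1$ first. If the claim fails, Lemma \ref{gap} gives a subsheaf $\cF\subset T_{P_i}$. As in Step 1, it is invariant under the lift of $g$.

Let $\gamma=H^{in-1}\xi^{in-1}$, a cycle over a general complete intersection curve in $Y^i$. Over such a curve, both $\xi$ and $T_{P_i}$ are nef. Moreover $\xi\cdot\gamma=0$ and $K_{P_i}=-in\xi$. So $\gamma$ is movable, $T_{P_i}$ is semistable of degree zero, and $-c_1(\cF)\cdot\gamma\lesssim1$.

Let $\cF'=\cF\cap T_{P_i/Y^i}$. Let $\cF''$ be the saturated image of $\cF$ in $\pi^*T_{Y^i}$, and $E_0$ the divisor of the map $\det(\cF/\cF')\to\det\cF''$. The classes $-c_1(\cF')$, $-c_1(\cF'')$ and $E_0$ have non-negative $\gamma$-degrees, and their sum is $-c_1(\cF)$. Write any one of them as $j\xi+\pi^*E$. The corresponding Pl\"ucker vector, or the equation of $E_0$, embeds $\cO(-E)$ in a tensor sheaf on $Y^i$. So $E$ is pseudoeffective, $g$-invariant and of bounded degree. By (b), $E\equiv0$.

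By Theorem \ref{structure}(iii), all three objects are invariant under $SL_n^i$ on a general fibre of $\pi$. The open orbit has complement of codimension at least two, so $E_0=0$.

Suppose that $\cF'\neq0$ and $i=1$. Then $\cF$ contains the tangent spaces to the fibres. By Lemma \ref{gap}(i), some section $u$ of $k_0M_1$ has order $\gtrsim\sigma_1k_0$ along a very general fibre. Multiply its powers by sections of $kH$ with prescribed jets (Step 1), and by sections of $kM_1$ which are independent on that fibre. There are $\gtrsim(Rk)^{n-1}$ of the latter, by \eqref{h0} and \eqref{full}. Using $\gtrsim\sigma_1$ suitably spaced powers of $u$, we get $\gtrsim\sigma_1k^n(Rk)^{n-1}$ sections of $4kM_1$ with independent initial terms along the fibre. This contradicts \eqref{h0}.

Suppose that $\cF'\neq0$ and $i=2$. At a point $[v:v']$, the space $\cF'$ contains a vector fixed by the unipotent radical of the stabilizer. Such a vector is tangent to the $\C^*$-orbit. By Lemma \ref{gap}(i), some section of $kM_2$ has order $\gtrsim\sigma_2k$ along a very general orbit, and then so do its eigencomponents. This contradicts \eqref{eigen} and the case $i=1$.

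So $\cF'=0$, and $\cF\to\cF''$ is an isomorphism in codimension one. Taking fixed vectors again, we see that $\cF''$ contains the line spanned by $\alpha v+\alpha'v'$, where $\alpha,\alpha'$ are constants and, say, $\alpha\neq0$. (For $i=1$ there is no $v'$.) This line lifts to $T_{P_i}$. Fixing the second variable, we obtain a holomorphic projective connection on the smooth locus of $Y$. The volume form normalizes it to an affine connection, which extends to the orbifold charts. Then $Q(H)=0$, contradicting Theorem \ref{structure}(iii).

\step6 {\it A Wronskian.}
By Step 5, $kM_2$ generates jets of order $m\asymp\sigma_2k$ at a general point. Choose $N\asymp R^{2n-1}k^{4n-1}$ eigenvectors forming a basis of these jets, and let $W$ be their span. Their Wronskian is a non-zero eigenvector in $H^0(NkM_2-j\xi)$, with $0\leq j\lesssim Nm$. The bound \eqref{eigen} holds for it, with $Nk$ in place of $k$.

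Embed $P_1$ in $P_2$ diagonally. Its conormal bundle has a filtration with quotients $\pi^*\Omega_Y$ and $\pi^*\Omega_Y(-\xi)$. By \eqref{h0}, vanishing to order $l\leq Rk$ along $P_1$ imposes at most
\[ \sum_{a+b<l}h^0\big(\Sym^a\Omega_Y\otimes\Sym^b\Omega_Y\otimes\Sym^{Rk-b}\Omega_Y(2kH)\big)\lesssim l^{2n}(Rk)^{n-1}k^n \]
conditions on sections of $kM_2$. This is at most $N/2$ for some $l\asymp R^{1/2}k$.

Compute the Wronskian in a basis of $W$ adapted to these conditions. Its order along $P_1$ is at least $N(l-m)/2\gtrsim R^{1/2}Nk$. Now \eqref{eigen} gives $\tau(M_1)\gtrsim R^{1/2}$, contradicting Step 5. \qed

\begin{remark}
The device of Step 6, which compares a $\C^*$-bundle over a square with its restriction to the diagonal, is not ours. We recall it from the recent approach to nonvanishing \cite{OAI}, with Frobenius in the role of the Wronskian.
\end{remark}

\begin{corollary}\label{half}
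Let $Y$ and $g$ be as in Theorem \ref{c2}. Let $D\neq0$ be nef, with $g^*D=\lambda D$ and $\lambda>1$. Put $\nu=\nu(D)$, and let $A$ be ample. Assume that $D^\nu A^{n-\nu-1}E>0$ for every non-zero $g$-invariant pseudoeffective real class $E$. Then $\nu=n/2$.
\end{corollary}

\pf Since $g$ preserves volumes, $0<\nu<n$. Let $H$ be a polarization very close to the ray of $D+tA$, and let $t\to0$. Condition (a) holds, because $(g^{\pm1})^*A$ is in the interior of the movable cone. We have $(D+tA)^n\asymp t^{n-\nu}$. So a non-zero invariant pseudoeffective integral class has degree $\gtrsim t^{-\nu/n}$, and (b) holds.

Therefore $c_2(Y)\cdot(D+tA)^{n-2}\asymp t^{(n-\nu)(n-2)/n}$. The left side is a polynomial in $t$, so $n$ divides $2\nu$. \qed

\section{Automorphisms of positive entropy}\label{entropy}

From now on $X$ is a Calabi-Yau manifold.

\subsection{Lifting automorphisms from the base of a fibration}

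Let $f:X\to Y$ be a fibration with general fibre $F$. Let $L$ be very ample on $X$, and let $\cV\subset N^1(X)$ be the span of the vertical divisors.

\begin{proposition}\label{lift}
Let $\Lambda$ be the group of automorphisms of $X$ which preserve $f$ and fix $L$ modulo $\cV$. Its image in $\Aut(Y)^*$ has finite index.
\end{proposition}

The argument is of the kind used to bound polarized fibrations \cite{JJZ}; compare also \cite[Lemma 2.7]{Xu}.

\medskip

\pf Choose a smooth open $Y^\circ\subset Y$, with complement of codimension at least two, over which $f$ is flat and $\cE=f_*\cO(L)$ is locally free. Let $r=\rk\cE$.

We use Viehweg's fibre product trick \cite{Vie}. On the $r$-fold fibre product, the determinant is a section of $L^{\boxtimes r}\otimes\det\cE^{-1}$. For large $m$, its divisor divided by $m$ is klt on the general fibre. Weak positivity of twisted pluricanonical direct images \cite{Fuj} then shows that $\cE^{\otimes r}\otimes\det\cE^{-1}(-mrK_Y)$ is weakly positive on $Y^\circ$. We also take $m>(L|_F)^{\dim F}$.

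Fix a very ample $A_0$ with $A_0+mrK_Y$ big, and let $A$ run through its $\Aut(Y)$-orbit. Extend $rL-f^*\det\cE+2f^*A$ to a divisor $L_A$ on $X$, with large coefficients along the divisors lying over $Y\setminus Y^\circ$. By weak positivity, a multiple of $L_A-f^*A$ has sections which embed $F$. So $L_A$ is big, and
\[ P_\sigma(L_A)\geq f^*A,\qquad P_\sigma(L_A)\equiv rL\pmod\cV. \]

We claim that $\vol(L_A)$ is bounded. Suppose that a section of $kL_A$ has order $sk$ along a very general fibre. Let $C\subset Y^\circ$ be a general complete intersection of members of $|A|$ through the image of this fibre. The numbers $A\cdot C$ and $K_Y\cdot C$ do not depend on $A$. On $f^{-1}(C)$, the class $L-s'F$ is $\Q$-effective for
\[ s'=\big\lfloor(s+\deg\cE|_C-2A\cdot C)/r\big\rfloor. \]
An effective representative, divided by $m$, is klt on the general fibre. So weak positivity gives $\deg\cE|_C-rs'-mrK_Y\cdot C\geq0$. Thus $s$ is bounded. Filtering sections by their order along $F$ now bounds the volume.

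By Theorem \ref{bounded}, the classes $P_\sigma(L_A)$ form finitely many $\Bir(X)$-orbits. Each of them dominates only finitely many integral nef classes. So the pairs $(P_\sigma(L_A),f^*A)$ also form finitely many orbits. A birational map taking one such pair to another descends to an automorphism of $Y$, and fixes $L$ modulo $\cV$. The group of all birational maps with these two properties therefore has finite index image in $\Aut(Y)^*$.

This group permutes the relative ample cones which meet $L+\cV$. There are finitely many, by Theorem \ref{base}(ii), and the stabilizer of the cone of $X$ is $\Lambda$. \qed

\subsection{Contracting periodic divisors}

Let $g\in\Aut(X)$, and let $D\neq0$ be a nef class with $g^*D=\lambda D$, $\lambda>1$. Put $\nu=\nu(D)$. We call a pseudoeffective class $E$ {\bf null} if $D^\nu A^{n-\nu-1}E=0$ for an ample class $A$.

\begin{lemma}\label{negative}
Let $E\neq0$ be null and fixed by a power of $g$. Let $j<\nu$ be maximal with $D^jA^{n-1-j}E>0$. Then $D^jA^{n-2-j}E^2<0$ for some ample $A$. In particular, $E$ is not in the closed movable cone.
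\end{lemma}

\pf Suppose not. The form $q_A(x,y)=D^jA^{n-2-j}xy$ has exactly one positive eigenvalue. The classes $D$ and $E$ are orthogonal, have non-negative squares, and pair positively with $A$. So $E-c(A)D$ lies in the kernel of $q_A$, where $c(A)=q_A(E,A)/q_A(D,A)>0$. This says that the derivative of $c$ vanishes, so $c$ is constant. But $c((g^k)^*A)=\lambda^kc(A)$ when $g^k$ fixes $E$. \qed

\medskip

By this lemma, the periodic null prime divisors are numerically independent. Let $B$ be their sum.

\begin{lemma}\label{contract}
There is a sequence $X\dashrightarrow X'$ of flops and divisorial contractions of $D$-trivial rays, which is an isomorphism outside $B$ and contracts all components of $B$. On $X'$, the map $g$ is an isomorphism in codimension one, and no power of $g$ fixes a non-zero null class.
\end{lemma}

\pf Fix $\delta>0$ and a klt boundary proportional to $B+\delta A$. Run a minimal model program using only $D$-trivial rays. It stops, by Theorem \ref{termination}. The remaining negative rays are finite in number and $D$-positive, so $B+\delta A+lD$ is nef on the last model for large $l$. Hence its negative part $N_\delta$ on $X$ is a subdivisor of $B$ supported on contracted divisors.

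Suppose that some component of $B$ survives along a sequence $\delta\to0$. Passing to a subsequence, put $E=B-\lim N_\delta\neq0$. Define $j$ for $E$ as in Lemma \ref{negative}, and let $q$ be any of the forms in its proof. For each component $G$ of $E$ we have $q(D,G)=0$. Since positive parts are movable, $q(B+\delta A-N_\delta,G)\geq0$. In the limit $q(E,E)\geq0$, a contradiction.

So $B$ is contracted for small $\delta$. Since $B$ is $g$-invariant, $g$ is an isomorphism in codimension one on $X'$.

Choose a common resolution which is an isomorphism over $X\setminus B$. Then $D^\nu$ vanishes on every divisor lying over $B$. So a null class $E$ on $X'$ pulls back to a null class on $X$. If $E$ is periodic, so is the positive part of this pull-back, which then vanishes by Lemma \ref{negative}. Thus $E$ is a combination of periodic null prime divisors, and none of these remains on $X'$. \qed

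\subsection{The splitting theorem}

\begin{theorem}\label{split}
Suppose that $X$ is not birational to a finite quotient of an abelian variety. Let $g$, $\lambda$, $D$ be as above. Assume that $\|(g^{\pm k})^*\|\lesssim k^a\lambda^k$, and that either $a=0$ or $D$ is the Ces\`aro limit of $k^{-a}\lambda^{-k}(g^k)^*A$ for an ample $A$. Then one of the following holds.
\begin{description}
\item[(i)] There is an invariant fibration $X\to Y$ such that a power of $g$ lying in $\Gamma$ has spectral radius greater than $1$ on $N^1(Y)$.
\item[(ii)] We have $a=0$, and $D+D^-$ is big for some nef class $D^-$ with $g^*D^-=\lambda^{-1}D^-$.
\end{description}
\end{theorem}

If $g$ has positive entropy, the hypotheses can be met for whichever of $g$ and $g^{-1}$ has the faster growth.

\medskip

\pf We may replace $g$ by a power, since averaging recovers (ii) for $g$ itself. Take $X'$ from Lemma \ref{contract}. Let
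\[ \tilde X=\Ab\times\prod Y_i\longrightarrow X' \]
be the cover of Theorem \ref{structure}(i), with $\Ab$ abelian and Galois group $\Theta$.

The smooth locus of $X'$ has finitely many covers of each degree. So a power of $g$ lifts to $\tilde X$ and commutes with $\Theta$. A further power preserves the summands of the tangent sheaf, and is therefore a product of maps of the factors. These are isomorphisms in codimension one, and their iterates satisfy the same growth bound as those of $g$.

Write $D=D_\Ab+\sum D_i$, and let $I=\{i:D_i\neq0\}$. An invariant null class on $Y_i$ would give one on $X'$. So for $i\in I$ we have $\dim Y_i=2\nu(D_i)$. This follows from Corollary \ref{half} for a Calabi-Yau factor, and from the Fujiki relation for a symplectic one.

\step1 {\it If $I\neq\emptyset$, then $a=0$.}
In Steps 1 and 2 we work on a small $\Q$-factorialization of a factor $Y_i$, $i\in I$, of dimension $2m$. We drop the index $i$.

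Let $A$ be ample. Regard $A'=g^*A$ and $u_k=\lambda^{-k}(g^k)^*A$ as nef classes on blow-ups. For $0\leq j<m$, let $q_j$ be the bilinear form defined by $D^{m-1}A^jA'^{\,m-1-j}$. It has one positive eigenvalue, and $D$ is isotropic for it. Applying $g^{-k}$, we find
\[ \beta:=q_j(D,u_k)\lesssim\lambda^{-k(m+1)}(k^a\lambda^k)^{m-1}, \]
which is exponentially small. The class $z=A/q_j(D,A)-A'/q_j(D,A')$ is orthogonal to $D$. As $q_j(u_k,u_k)\geq0$, the Hodge index theorem gives $|q_j(u_k,z)|\lesssim\beta+(\beta k^a)^{1/2}$. Summing over $j$, we see that
\[ c_k=\frac{D^{m-1}u_kA^m}{D^mA^m}\qquad\text{and}\qquad \frac{D^{m-1}u_kA'^{\,m}}{D^mA'^{\,m}}=c_{k-1} \]
differ by an exponentially small amount. So $c_k$ is bounded. If $a>0$, the description of $D$ as a Ces\`aro limit then gives $D^mA^m=0$, which is false.

\step2 {\it The factors with $i\in I$.}
The classes
\[ x_k=D+\lambda^{-k}(g^{-k})^*A=\lambda^k(g^{-k})^*(D+\lambda^{-2k}A) \]
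are bounded, and their volumes are bounded below. Each $x_k$ lies in the image of the ample cone under $(g^{-k})^*$. By local finiteness, a power of $g$ preserves the ample cone, and so is biregular.

Averaging the limit points of $x_k-D$, we obtain a nef class $D^-$ with $g^*D^-=\lambda^{-1}D^-$ and $D+D^-$ big. Let $\bar Y$ be the contraction defined by $D+D^-$. Since this class is semiample, its positive degrees on curves are bounded away from zero. Applying this to the iterates of a curve, we see that a $D$-trivial curve is also $D^-$-trivial. So the morphism to $\bar Y$ contracts exactly the $D$-trivial curves. It factors through $Y_i$, and $g$ acts on $\bar Y$ biregularly.

\step3 {\it Descent to $X$.}
If $I\neq\emptyset$, put $Y=(\prod_{i\in I}\bar Y_i)/\Theta$. Otherwise put $Y=\bar\Ab/\Theta$, where $\bar\Ab$ is the quotient of $\Ab$ by the largest abelian subvariety on which $D$ vanishes.

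In both cases $X'\to Y$ contracts all $D$-trivial curves. This property passes backwards through $D$-trivial flops and contractions. We thus get a $g$-equivariant morphism $f:X\to Y$ contracting all $D$-trivial curves.

If $f$ is birational, then $I\neq\emptyset$ by our assumption on $X$, and (ii) holds by Steps 1 and 2. So let $f$ be a fibration. It suffices to show that the classes $\gamma^*f^*N$, for $\gamma\in\Gamma$ and some ample $N$ on $Y$, are all trivial on a covering family of curves. Indeed, finitely many of them span the same space as all of them, and their sum defines the fibration required in (i).

\step4 {\it The case $I\neq\emptyset$.}
The space $\cV$ is the kernel of $N^1(X)\to N^1(F)$. This is because $N^1(\tilde X)$ is the direct sum of the spaces of the factors, and the horizontal components of $B$ are exceptional on $F$.

By Proposition \ref{lift}, some $h\in\Lambda\cap\Gamma$ acts on $N^1(Y)$ as a positive power of $g$. We check that its eigenvalues on $N^1(X)/f^*N^1(Y)$ have modulus one. On $N^1(X)/\cV$, it preserves the Hodge norm of $L|_F$. Next, it permutes the finitely many prime divisors which are $f$-exceptional or lie in reducible preimages of prime divisors. Modulo these, $\cV/f^*N^1(Y)$ is a quotient of the space of Weil divisor classes on $Y$ modulo Cartier ones. On this last space, $h$ preserves the finite fan of small $\Q$-factorializations of $Y$.

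Decompose $N^1(X)=\bigoplus V_t$ and $\g=\operatorname{Lie}\bG=\bigoplus\g_t$ according to the logarithms $t$ of the moduli of the eigenvalues of $h$. The space $V'=\bigoplus_{t\neq0}V_t$ lies in $f^*N^1(Y)$. By Step 2, it contains the pull-back of an ample class. The space
\[ V''=V'+\sum_{t\neq0}\g_{-t}V_t \]
is $\g$-invariant.

Let $b=\dim Y$, let $x$ be the pull-back of an ample class, and let $\zeta\in\g$. Since $\g$ preserves the intersection form, the relation $x^{b+1}=0$ gives $x^b\cdot\zeta x\equiv0$. Hence $\zeta x\in\cV$. Such classes $x$ span $f^*N^1(Y)$, so $V''\subset\cV$. This is what we needed.

\step5 {\it The case $I=\emptyset$.}
Now $D=D_\Ab$, and $Z=\prod Y_i$ has positive dimension by our assumption on $X$. As $\lambda$ is an algebraic unit, there is a $\sigma\in\Aut(\C)$ with $|\lambda^\sigma|<1$.

The eigenvalues of $g$ on $H^1(\Ab,\C)$ have moduli in $[\lambda^{-1/2},\lambda^{1/2}]$. Write $H^1(\Ab,\C)=U\oplus U'$, where $U$ corresponds to the modulus $\lambda^{1/2}$ and $U'$ to the others. Then $D\in\wedge^2U$ and $D^\sigma\in\wedge^2U'$. So $\theta=(D^\sigma)^\nu$ satisfies $D^\nu\theta\neq0$.

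Take a resolution of $\tilde X$ which maps to $X$ and is an isomorphism over $X\setminus B$. The class $D^\nu$ restricts to zero in the cohomology of each divisor over $B$. By conjugation, so does $\theta$. It also follows that these divisors do not dominate $\Ab$, so a general fibre $\{p\}\times Z$ maps to $X\setminus B$.

For $\gamma\in\bG$ we have $(\gamma D)^{\nu+1}=0$ in cohomology. Write the class induced by $\gamma D$ on $\tilde X$ as $x_\Ab+x_Z$. Multiplication by $\theta$ removes the exceptional terms, so $(x_\Ab+x_Z)^{\nu+1}\theta=0$. Taking a K\"unneth component, we see that $x_\Ab^\nu\theta=0$ or $x_Z=0$. The first alternative fails at $\gamma=1$. Since $\bG$ is irreducible, $x_Z=0$ for all $\gamma$.

So for $\gamma\in\Gamma$, the class $\gamma^*D$ is trivial on the image of $\{p\}\times Z$. As $f$ contracts all $D$-trivial curves, $\gamma^*f^*N$ is trivial there too. \qed

\begin{lemma}\label{spectrum}
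In case (ii), $g$ fixes no non-zero nef class, and its eigenvalues have modulus $\lambda^{\pm1}$ or $1$. The generalized eigenspaces of modulus $\lambda^{\pm1}$ are pulled back from the contraction defined by $N=D+D^-$. If $X$ has no invariant fibration, then $\lambda^{\pm1}$ are simple eigenvalues.
\end{lemma}

\pf Comparing eigenvalues in the expansion of $N^n$, we see that $n$ is even. Then $N^{n-1}E=0$ for every invariant class $E$. As $N$ is big, such a class can be nef only if it is zero.

Let $X\to Y$ be the contraction defined by $N$. Its relative nef cone is rational polyhedral, so $g$ has finite order on $N^1(X/Y)$. Let $y\in N^1(Y)_\C$ be an eigenvector. By the Hodge index theorem, $N^{n-1}y\neq0$ or $N^{n-2}y\bar y\neq0$. In both cases, expanding the power of $N$ shows that the modulus of the eigenvalue is an integral power of $\lambda$. By the growth bound, it is $\lambda^{\pm1}$ or $1$.

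Suppose there is no invariant fibration. Since $a=0$, Theorem \ref{split} applies to every non-zero nef $\lambda$-eigenvector $D$, and gives (ii). For any real $\lambda$-eigenvector $y$ and small $\epsilon$, the class $N+\epsilon y$ is then nef. Applying $\lambda^{-k}(g^k)^*$ and passing to the limit, we see that $D+\epsilon y$ is nef.

So the nef classes in the $\lambda$-eigenspace form a closed pointed cone which is open away from the origin. The eigenspace must be a line. There is no Jordan block, because $a=0$. The same argument applies to $g^{-1}$. \qed

\section{The proof of finite generation}\label{final}

Let $X$ be as in Theorem \ref{main}. We have to show that $\Gamma$ is finitely generated, and we may assume that its image in $\bG$ is not virtually solvable.

\subsection{Manifolds with an invariant fibration}

Choose an invariant fibration $f:X\to Y$ whose base has maximal Picard number. By Proposition \ref{lift} and Theorem \ref{base}(i), the image of $\Gamma$ in $GL(N^1(Y))$ is finitely generated. Let $\Gamma_0$ be the kernel. If it has no element of positive entropy, we are done.

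Otherwise, apply Theorem \ref{split} to such an element or its inverse. Case (ii) is excluded by Lemma \ref{spectrum}. We get an invariant fibration $f':X\to Y'$ such that $\Gamma_0$ acts non-trivially on $N^1(Y')$. By maximality, $(f,f')$ is generically finite. So the pull-back $A'$ of an ample class on $Y'$ is big on the general fibre $F$ of $f$.

Let $\Lambda$ be the group of Proposition \ref{lift} for $f$, intersected with $\Gamma$. Then $\Lambda\Gamma_0$ has finite index in $\Gamma$. Let $\Gamma_1\subset\Gamma_0$ be the subgroup of elements which act on $N^1(Y')$ in the same way as some element of $\Lambda$.

For $\gamma\in\Gamma_1$, the $L$-degree of $(\gamma^k)^*A'|_F$ does not depend on $k$. By the product formula for dynamical degrees \cite{DN}, $\gamma$ has zero entropy. So $\Gamma_1$ and its subgroup $\Lambda\cap\Gamma_0$ are finitely generated. Hence $\Lambda$ is finitely generated as well.

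The image of $\Lambda\Gamma_0$ in $GL(N^1(Y'))$ is also finitely generated, by Proposition \ref{lift} and Theorem \ref{base}(i) applied to $f'$. So it is generated by the images of $\Lambda$ and of finitely many $\gamma_i\in\Gamma_0$. An element of $\Lambda\Gamma_0$ acting trivially on $N^1(Y')$ lies in $\Lambda\Gamma_1$. Therefore $\Lambda$, $\Gamma_1$ and the $\gamma_i$ generate $\Lambda\Gamma_0$.

\subsection{Manifolds without invariant fibrations}

Let $\mathbf U$ be the unipotent radical of $\bG$. By Lemma \ref{spectrum}, the Jordan projections of the elements of $\Gamma$ in $\bG/\mathbf U$ lie on finitely many lines. By Benoist's theorem \cite{Ben}, the closed cone they generate is convex and has non-empty interior. So $\bG/\mathbf U$ has real rank one. Since $\Gamma$ is discrete and not virtually solvable, the associated symmetric space $\mathbb H$ is negatively curved.

Fix $g\in\Gamma$ of positive entropy, with classes $D=D^+$ and $D^-$ as in Theorem \ref{split}. Normalize $N=D+D^-$ so that $N^n=1$. Choose a Levi subgroup containing the semisimple part of $g$. The hyperbolic part of $g$ defines gradings $N^1(X)=V_{-1}\oplus V_0\oplus V_1$ and $\g=\bigoplus\g_j$.

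\begin{lemma}\label{lines}
The algebra $\g_0$ preserves the lines $\R D$ and $\R D^-$.
\end{lemma}

\pf The algebra $\g_0$ is the sum of the line defining the grading, the Lie algebra of a compact group containing the elliptic part of $g$, and $\g_0\cap\operatorname{Lie}\mathbf U$. Let $\zeta$ belong to one of the last two summands.

The coefficient of $D$ in the eigenspace decomposition of $\zeta D$ is zero, and in that of $\zeta^2D$ it is non-positive. In the compact case, this holds because $\zeta$ is skew-symmetric for an invariant metric on $V_1$. In the unipotent case, both coefficients vanish. Indeed, $\zeta$ lies in the radical of the associative algebra generated by $\bG$, and this algebra contains the rank one projector onto $\R D$. The same holds for $D^-$.

The other eigenspaces in $V_{\pm1}$ are killed by $N^{n-1}$. So $N^{n-1}\cdot\zeta N=0$ and $N^{n-1}\cdot\zeta^2N\leq0$. Differentiating $(e^{t\zeta}N)^n=1$ twice gives
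\[ N^{n-1}\cdot\zeta^2N+(n-1)N^{n-2}(\zeta N)^2=0. \]
The class $\zeta N\in V_1\oplus V_{-1}$ comes from the contraction on which $N$ is ample. The Hodge index theorem forces $\zeta N=0$. \qed

\medskip

Let $\xi^\pm\in\partial\mathbb H$ be the endpoints of the axis of $g$, and $o$ a point of this axis. By Lemma \ref{lines}, the connected algebraic subgroups with Lie algebras $\g_{\geq0}$ and $\g_{\leq0}$ preserve $\R D$ and $\R D^-$ respectively.

Let $\mathcal C\subset\mathbb H$ be the union of the geodesics with endpoints $\gamma\xi^+\neq\gamma'\xi^-$, for $\gamma,\gamma'\in\Gamma$. The Levi subgroup is transitive on pairs of distinct boundary points, and $\mathbf U=\mathbf U_{\geq0}\mathbf U_{<0}$. Therefore, for each point $p$ of such a geodesic, there is an $h\in\bG(\R)^\circ$ with
\[ ho=p,\qquad hD\in\R\,\gamma D,\qquad hD^-\in\R\,\gamma'D^-. \]
With suitable signs, $N_p=\pm hD\pm hD^-$ is a sum of two nef classes, and $N_p^n=1$.

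The group $\bG$ has Zariski dense integer points, so it has no non-trivial rational characters. By the theorem of Borel and Harish-Chandra, $\bG(\Z)$ acts on $\mathbb H$ as a lattice. Remove from $\mathbb H$ any $\bG(\Z)$-invariant system of disjoint horoballs at the cusps, and call the rest $\mathbb H_0$.

\begin{lemma}
The set $\mathcal C\cap\mathbb H_0$ lies in the $\Gamma$-orbit of a bounded set.
\end{lemma}

\pf The group $\bG(\Z)$ is cocompact on $\mathbb H_0$, and $\mathbf U(\Z)$ is cocompact in $\mathbf U(\R)$. So for $p\in\mathcal C\cap\mathbb H_0$, the class $N_p$ is a $\bG(\Z)$-translate of a bounded class. Since $\bG$ preserves the intersection form, the lattice has a basis of bounded $N_p$-norm.

By Corollary \ref{compact}, after a translation by $\Gamma$ the class $N_p$ is bounded. Then its two nef summands are bounded too. In the semisimplification of $N^1(X)$, their norms are exponentials of Busemann functions of $h^{-1}o$ at $\xi^+$ and at $\xi^-$. Two horoballs with distinct centres have bounded intersection. So $h^{-1}o$, and hence $p=ho$, is at bounded distance from $o$. \qed

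\medskip

As $\mathbb H$ is Gromov hyperbolic, the segments $[o,\gamma o]$, $\gamma\in\Gamma$, stay at bounded distance from $\mathcal C$. The lemma holds for every system of horoballs. So there is a bounded set $K\ni o$ whose $\Gamma$-translates cover the parts of these segments lying in $\mathbb H_0$.

Follow such a segment, recording the translates of $K$ which it visits. Two nearby points of $\mathbb H_0$ give elements of $\Gamma$ which differ by one of finitely many elements, modulo the kernel of the action on $\mathbb H$. The entry and exit points of a horoball give elements which differ by a member of one of finitely many cosets of stabilizers of horoballs meeting $K$. Only finitely many horoballs meet $K$.

The kernel and these stabilizers contain no element of positive entropy, so they are finitely generated. Therefore $\Gamma$ is finitely generated. This completes the proof of Theorem \ref{main}. \qed

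{\small
\begin{thebibliography}{BCHM}
\bibitem[Amb]{Amb} F. Ambro, {\it The moduli b-divisor of an lc-trivial fibration}, Compos. Math. 141 (2005).
\bibitem[AI]{AI} F. Ambro, A. Ito, {\it Successive minima of line bundles}, Adv. Math. 365 (2020).
\bibitem[AV]{AV} E. Amerik, M. Verbitsky, {\it Morrison-Kawamata cone conjecture for hyperk\"ahler manifolds}, Ann. Sci. ENS 50 (2017).
\bibitem[Ben]{Ben} Y. Benoist, {\it Propri\'et\'es asymptotiques des groupes lin\'eaires}, GAFA 7 (1997).
\bibitem[Bir]{Bir} C. Birkar, {\it Geometry of polarised varieties}, Publ. Math. IHES 137 (2023).
\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, {\it Existence of minimal models for varieties of log general type}, J. AMS 23 (2010).
\bibitem[CP]{CP} F. Campana, M. P\u aun, {\it Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IHES 129 (2019).
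\bibitem[CF]{CF} A. Cattaneo, L. Fu, {\it Finiteness of Klein actions and real structures on compact hyperk\"ahler manifolds}, Math. Ann. 375 (2019).
\bibitem[DN]{DN} T.-C. Dinh, V.-A. Nguy\^en, {\it Comparison of dynamical degrees for semi-conjugate meromorphic maps}, Comment. Math. Helv. 86 (2011).
\bibitem[DO]{DO} T.-C. Dinh, K. Oguiso, {\it A surface with discrete and nonfinitely generated automorphism group}, Duke Math. J. 168 (2019).
\bibitem[EKL]{EKL} L. Ein, O. K\"uchle, R. Lazarsfeld, {\it Local positivity of ample line bundles}, J. Diff. Geom. 42 (1995).
\bibitem[Fuj]{Fuj} O. Fujino, {\it Notes on the weak positivity theorems}, Adv. Stud. Pure Math. 74 (2017).
\bibitem[GGK]{GGK} D. Greb, H. Guenancia, S. Kebekus, {\it Klt varieties with trivial canonical class: holonomy, differential forms, and fundamental groups}, Geom. Topol. 23 (2019).
\bibitem[HPX]{HPX} A. H\"oring, G. Pacienza, Z. Xie, {\it On the relative cone conjecture for families of IHS manifolds}, arXiv:2410.11987.
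\bibitem[HP]{HP} A. H\"oring, T. Peternell, {\it Algebraic integrability of foliations with numerically trivial canonical bundle}, Invent. Math. 216 (2019).
\bibitem[HH]{HH} Z. Hu, Z. Huang, {\it Termination and finiteness of log canonical MMPs with an ample divisor in the boundary}, arXiv:2612.37599.
\bibitem[JJZ]{JJZ} X. Jiang, J. Jiao, M. Zhu, {\it Boundedness of polarized log Calabi-Yau fibrations with bounded bases}, arXiv:2504.05243.
\bibitem[Kaw]{Kaw} Y. Kawamata, {\it On the cone of divisors of Calabi-Yau fiber spaces}, Internat. J. Math. 8 (1997).
\bibitem[KL]{KL} J. Koll\'ar, M. Larsen, {\it Quotients of Calabi-Yau varieties}, Progr. Math. 270 (2009).
\bibitem[LOP]{LOP} V. Lazi\'c, K. Oguiso, T. Peternell, {\it Automorphisms of Calabi-Yau threefolds with Picard number three}, Adv. Stud. Pure Math. 74 (2017).
\bibitem[LP]{LP} V. Lazi\'c, T. Peternell, {\it On the cone conjecture for Calabi-Yau manifolds with Picard number two}, Math. Res. Lett. 20 (2013).
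\bibitem[Les]{Les} J. Lesieutre, {\it A projective variety with discrete, non-finitely generated automorphism group}, Invent. Math. 212 (2018).
\bibitem[LZ]{LZ} Z. Li, H. Zhao, {\it On the relative Morrison-Kawamata cone conjecture}, arXiv:2206.13701.
\bibitem[Loo]{Loo} E. Looijenga, {\it Discrete automorphism groups of convex cones of finite type}, Compos. Math. 150 (2014).
\bibitem[LT]{LT} S. Lu, B. Taji, {\it A characterization of finite quotients of abelian varieties}, IMRN (2018).
\bibitem[Mor]{Mor} D. Morrison, {\it Compactifications of moduli spaces inspired by mirror symmetry}, Ast\'erisque 218 (1993).
\bibitem[Nm]{Naka} M. Nakamaye, {\it Seshadri constants at very general points}, Trans. AMS 357 (2005).
\bibitem[Ny]{Nak} N. Nakayama, {\it Zariski-decomposition and abundance}, MSJ Memoirs 14 (2004).
\bibitem[OAI]{OAI} OpenAI, {\it Log abundance in characteristic zero}, and {\it Minimal models and Mori fibre spaces for generalized log canonical $\Q$-pairs}, preprints (2026), github.com/openai/math.
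\bibitem[Ser]{Ser} D. Serebrennikov, {\it Constructibility aspects of the cone conjecture}, arXiv:2604.27303.
\bibitem[Vie]{Vie} E. Viehweg, {\it Weak positivity and the additivity of the Kodaira dimension for certain fibre spaces}, Adv. Stud. Pure Math. 1 (1983).
\bibitem[Xu]{Xu} F. Xu, {\it On the cone conjecture and boundedness of rationally connected pairs}, arXiv:2612.18546.
\end{thebibliography}}

\end{document}
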